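\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Uc}{{\cal U}}
\newcommand{\Gc}{{\cal G}}
\newcommand{\tc}{t_{\rm c}}
\newcommand{\Pc}{\P_{\rm c}}
\newcommand{\Ec}{\E_{\rm c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\di}{\mathrm{d}}
\newcommand{\dds}{\frac{\di}{\di s}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\begin{document}

\title{Compact avalanches and hyperscaling in the Bak-Sneppen model below four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
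The scaling theory of the Bak-Sneppen model, due to Paczuski, Maslov and Bak,
rests on the assumption that in low dimensions large avalanches are compact.
For $d=3$, simulations have been used both to reject and to support this
assumption. We prove it for the nearest-neighbor model on $\Z^d$ with $d\leq 3$:
a critical avalanche that reaches distance $r$ contains, with high probability,
a whole ball with radius of order $r$. We also prove the resulting scaling and
hyperscaling relations, as estimates up to multiplicative constants. They
express the critical tails of the radius, volume and duration, and the
probability of an infinite avalanche above the critical point, in terms of the
subcritical correlation length and mean duration. In particular, critical
avalanches are finite and their tails lie between two power laws. We neither
assume nor prove that critical exponents exist.
\end{abstract}

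\tableofcontents

\section{Introduction and results}

\subsection{Main results}

Give each site of $\Z^d$ a \emph{fitness}, which initially is $0$ at the origin
and $\infty$ elsewhere. In each step, the site with the lowest fitness and its
$2d$ neighbors are \emph{refreshed}: they get new, independent, exponentially
distributed fitnesses with mean one. This is the dynamics of Bak and Sneppen
\cite{BS93}. The map $t\mapsto 1-e^{-t}$ turns it into the usual version with
uniform fitnesses.

For a \emph{level} $t\geq 0$, let $T_t\in\{1,2,\ldots,\infty\}$ be the first
step after which all fitnesses exceed $t$. The first $T_t$ steps form the
\emph{$t$-avalanche}. We call $T_t$ its \emph{duration} and the set $A_t$ of
sites that it refreshes its \emph{range}. Writing
$\La_r:=\{x\in\Z^d:|x|\leq r\}$ for the Euclidean ball, we define its
\emph{radius} and \emph{inradius} by
\be
R_t:=\sup_{x\in A_t}|x|,\qquad
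I_t:=\sup\{r\in\N:x+\La_r\subset A_t\mbox{ for some }x\in\Z^d\}.
\ee
Note that $1\leq I_t\leq R_t\leq|A_t|$. We set
\be
m(t):=\E|A_t|,\qquad D(t):=\E[T_t],\qquad \tc:=\sup\{t:m(t)<\infty\}.
\ee
One has $0<\tc<\infty$, and $\tc$ is the level that the model selects by itself.
Indeed, H\'enard \cite{Hen26b} has shown that in equilibrium on a large torus,
the fitnesses at any fixed sites are asymptotically independent and distributed
as $\tc$ plus an exponential variable. Each excursion of the minimal fitness
below $\tc$ is a copy of the $\tc$-avalanche until it wraps around the torus.
Self-organized criticality in this model is therefore a question about the
$\tc$-avalanche.

Below, $c$ and $C$ denote positive, finite constants that may change from line
to line and depend only on $d$, unless indicated otherwise. We write $f\asymp g$
if $cg\leq f\leq Cg$. Our first theorem describes the shape of a large critical
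avalanche.

\begin{theorem}[Critical avalanches are compact]\label{T:compact}
Let $d\leq 3$. Then, for all $r\geq 1$ and $0<\delta<1$,
\be
\P\big[\delta r\leq I_{\tc}\leq R_{\tc}\leq r/\delta\,\big|\,R_{\tc}\geq r\big]
\geq 1-C\delta^c.
\ee
\end{theorem}

In one dimension the range is an interval, so the lower bound on $I_{\tc}$ is
of interest for $d=2,3$. For $0\leq t<\tc$, define the \emph{correlation length}
$\xi(t)$ and a function $\Pi(t)$ by
\be
\xi(t)^2:=\frac{1}{m(t)}\,\E\sum_{x\in A_t}|x|^2,\qquad
\Pi(t):=\frac{1}{(\tc-t)\,\xi(t)^d}.
\ee
The next theorem says that the two subcritical functions $\xi$ and $D$ determine
the tails at $\tc$ and the survival probability above $\tc$.

\begin{theorem}[Hyperscaling]\label{T:hyper}
Let $d\leq 3$. Uniformly in $0\leq t<\tc$, with $\eps:=\tc-t$ and with
$\xi,D,\Pi$ evaluated at $t$,
\be\label{hyper}
\P[R_{\tc}\geq\xi]\asymp\P\big[|A_{\tc}|\geq\xi^d\big]
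\asymp\P[T_{\tc}\geq D/\Pi]\asymp\P[T_{\tc+\eps}=\infty]\asymp\Pi.
\ee
For each integer $j\geq 1$ one has $\E|A_t|^j\asymp\Pi\,\xi^{dj}$, with constants
depending on $j$. Moreover,
\be\label{duration}
\P\big[\delta D/\Pi\leq T_{\tc}\leq\delta^{-1}D/\Pi\,\big|\,R_{\tc}\geq\xi\big]
\geq 1-C\delta^c\qquad(0<\delta<1).
\ee
\end{theorem}

\begin{theorem}[Power-law bounds]\label{T:power}
Let $d\leq 3$ and let $f$ be any of the functions $\xi$, $1/\Pi$ and $D/m$. Then
\be
c\Big(\frac{\tc-t}{\tc-t'}\Big)^c\leq\frac{f(t')}{f(t)}
\leq C\Big(\frac{\tc-t}{\tc-t'}\Big)^C\qquad(0\leq t\leq t'<\tc).
\ee
In particular, the critical avalanche is a.s.\ finite, and each of the random
variables $X=R_{\tc}$, $|A_{\tc}|$, $T_{\tc}$ satisfies
$cn^{-C}\leq\P[X\geq n]\leq Cn^{-c}$ for $n\geq 1$.
\end{theorem}

To translate this into the language of exponents, suppose for a moment that
$\xi=\eps^{-\nu+o(1)}$ and $D=\eps^{-\gamma+o(1)}$ as $\eps\downarrow 0$. Since
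$m\asymp 1/\eps$ (see (\ref{m}) below), Theorem~\ref{T:power} gives $d\nu>1$ and
$\gamma>1$, whereas the mean-field value of $\gamma$ is $1$. By
Theorem~\ref{T:hyper},
\[
\P[T_{\tc+\eps}=\infty]=\eps^{\beta+o(1)},\quad
\P[R_{\tc}\geq r]=r^{-\beta/\nu+o(1)},\quad
\P[T_{\tc}\geq n]=n^{1-\tau+o(1)},
\]
and a critical avalanche conditioned to reach distance $r$ lasts
$r^{d_{\rm f}+o(1)}$ steps, in probability, where
\be
\beta=d\nu-1,\qquad\tau=1+\frac{\beta}{\beta+\gamma},\qquad
d_{\rm f}=\frac{\beta+\gamma}{\nu}>d.
\ee
In terms of the cut-off exponent $\sigma:=1/(\nu d_{\rm f})$, we obtain the
relations predicted in \cite{PMB96}:
\be\label{PMB}
\sigma=1-\tau+d/d_{\rm f},\qquad\gamma=(2-\tau)/\sigma.
\ee

\subsection{Relation to known results}

\subsubsection*{Rank-based models}

Our starting point is the paper of Swart \cite{Swa17}. It finds the critical
point of a Markov chain that is driven by its lowest particle, and surveys other
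chains of this kind. As explained there, what remains to be done once the
threshold is known is to establish critical behavior at and near it. This has
been achieved for some models without spatial structure, such as the mean-field
Bak-Sneppen model \cite{MS12}, which can be compared with a branching process,
and a queueing model \cite{FS16}, which reduces to a random walk.

\subsubsection*{Rigorous results for the Bak-Sneppen model}

Meester and Znamenski \cite{MZ03,MZ04} gave a rigorous form to the hierarchy of
avalanches within avalanches that was used in \cite{Mas96,PMB96}. They reduced
the problem of the equilibrium law on the circle to the equality of certain
thresholds. H\'enard \cite{Hen26b} proved this equality in every dimension,
together with the bound $m(t)\leq 10/(\tc-t)$, exponential moments of $|A_t|$ for
$t<\tc$, and the limit theorem quoted above. These theorems do not address the
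geometry of the critical avalanche, nor whether it is finite.

Critical estimates are known for the one-sided model on $\Z$, where the range
satisfies a closed equation. For that model, it is shown in \cite{Hen26a} that
the critical avalanche is finite and reaches distance $r$ with probability at
least $cr^{-1/2}$.

\subsubsection*{The compactness question}

Paczuski, Maslov and Bak \cite{PMB96} derived (\ref{PMB}) from the explicit
assumption that below the upper critical dimension, an avalanche of radius $r$
covers of order $r^d$ sites. On the basis of simulations, De Los Rios, Marsili
and Vendruscolo \cite{DMV98} concluded that avalanches are instead fractal for
all $d>2$, and that the upper critical dimension is $8$. Boettcher and Paczuski
\cite{BP00}, with a different algorithm, found compact avalanches for $d<4$ and
upper critical dimension $4$. Theorem~\ref{T:compact} decides the case $d=3$ in
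favor of \cite{PMB96,BP00}. It gives more than they assumed, since it produces a
ball without holes.

\subsubsection*{Percolation}

The form of Theorem~\ref{T:hyper} is modeled on Kesten's scaling relations for
planar percolation \cite{Kes87}, but our proof does not use planarity. We show
that the interaction between avalanches cannot stay weak for long, because they
would then outgrow the available space. Hutchcroft \cite{Hut22} uses an idea of
this kind for hierarchical percolation. Differential inequalities of Burgers
type, as in Lemma~\ref{L:volume}, go back to \cite{AB87}; one in the opposite
direction is the main tool of \cite{Hen26b}. Treating clusters of small and
large volume separately in order to bound the radius, as we do in
Section~\ref{S:radius}, is familiar from \cite{KN11}.

\section{Proofs}

From now on, $d\leq 3$. The proofs revolve around a number $B\in[0,1]$ that
measures how much an avalanche overlaps with a copy of itself. In
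Section~\ref{S:ineq} we show that when $B$ is small, the typical volume grows
faster than $\xi^d$. This is the only place where $d<4$ matters. In
Section~\ref{S:dense} we show by Fourier analysis that when $B$ is not small,
in an averaged sense, the volume is already of order $\xi^d$. Together, these
facts give a positive density on all scales. In Section~\ref{S:balls} we improve
positive density to the presence of a ball, and in Section~\ref{S:radius} we rule
out long, thin avalanches.

\subsection{The growth process}

We use the following known facts.
\begin{enumerate}
\item Almost surely, $T_t<\infty$ if and only if $A_t$ is finite. In that case,
given the course of the $t$-avalanche, the fitnesses that it leaves on $A_t$ are
independent and distributed as $t$ plus an exponential variable. As a result,
when $t$ increases and as long as $A_t$ is finite, each $y\in A_t$ receives at
rate one a \emph{graft}
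\[
(A_t,T_t)\mapsto\big(A_t\cup(y+A'_t),\,T_t+T'_t\big),
\]
where the primes denote an independent $t$-avalanche. See \cite[Sect.~2]{MZ03}
and \cite[Prop.~2.1]{Hen26b}.
\item For $t<\tc$, all moments of $|A_t|$ are finite \cite[Thm~1.6]{Hen26b}.
\item For $t<\tc$, one has $D(t)=\exp\int_0^tm$. See \cite{MZ04} and
\cite[Lemma~2.2]{Hen26b}.
\end{enumerate}
By (i) and the compensation formula,
\be\label{forward}
\frac{\di}{\di t}\E f(A_t,T_t)
=\E\sum_{y\in A_t}\Big(f\big(A_t\cup(y+A'_t),T_t+T'_t\big)-f(A_t,T_t)\Big).
\ee
If $|f|$ is bounded by a polynomial in $|A|$, then by (ii) this holds on
$[0,\tc)$ with a continuous right-hand side. If $f$ is bounded, and constant on
$\{|A|>n\}$ for some $n$, then it holds in integrated form for all $t\geq 0$.

For $t<\tc$ and $t\leq t'$, we cut the $t'$-avalanche into \emph{$t$-pieces} at
the steps after which all fitnesses exceed $t$. The \emph{origin} of a piece is
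the site selected in its first step. In its later steps, a piece selects only
fitnesses that it has drawn itself. So given the past, each piece is a copy of
the $t$-avalanche, translated to its origin.

We call a class $\Uc$ of pairs $(A,T)$ \emph{increasing} if $(A,T)\in\Uc$ implies
$(\tilde A,\tilde T)\in\Uc$ whenever $\tilde A$ contains a translate of $A$ and
$\tilde T\geq T$.

\begin{lemma}[Small avalanches]\label{L:riccati}
Let $m_-(t)$ be either $\E[|A_t|\wedge n]$ with $n>0$, or
$\E\big[|A_t|;\,|A_t|<\infty,\,(A_t,T_t)\notin\Uc\big]$ with $\Uc$ increasing. Then
\be
1/m_-(t')\geq 1/m_-(t)-(t'-t)\qquad(0\leq t\leq t'<\infty).
\ee
\end{lemma}
\begin{proof}
Let $f=|A|\wedge n$ or $f=|A|1_{\{|A|\leq n,\,(A,T)\notin\Uc\}}$. In both cases
the sum in (\ref{forward}) is at most $f(A_t,T_t)f(A'_t,T'_t)$, so
$\frac{\di}{\di t}\E f\leq(\E f)^2$. Integrate this, and in the second case let
$n\to\infty$.
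\end{proof}

Fix $t<\tc$. Under a law $\P^*$, let $(A,T)$ be distributed as $(A_t,T_t)$ biased
by $|A_t|$, let $Y$ be a uniformly chosen point of $A$, and let $(A',T',Y')$ be an
independent copy of $(A,T,Y)$. Then $\E^*|Y|^2=\xi^2$, and $Y$ has the law
\be
p:=g/m,\qquad\mbox{where}\quad g(x):=\P[x\in A_t].
\ee
This law is invariant under the symmetries of the lattice that fix the origin.
We define the \emph{overlap} $B$ and the \emph{escape probability} $W$ by
\be\label{B}
B:=\P^*[Y+Y'\in A]=\E^*\Big[\frac{1}{|A|}\sum_{x,y\in A}p(x-y)\Big],\qquad
W:=\P^*[Y+Y'\notin A\,|\,A,Y].
\ee
The ordering argument in the next proof is that of \cite[Lemma~3.2]{Hen26b}. We
also need the local version (b).

\begin{lemma}[Escape]\label{L:escape}
{\rm(a)} For any class $\Uc$,
\[
\P^*\big[(A,T)\in\Uc,\ (A',T')\in\Uc,\ Y+Y'\notin A\big]
\geq\tfrac{1}{12}\,\P^*[(A,T)\in\Uc]^2.
\]
In particular, $B\leq 11/12$.

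{\rm(b)} If $\phi:\Z^d\to[0,1]$ and $\eta:=\E^*\phi(Y)\geq 8/m$, then
$\E^*[\phi(Y)W]\geq 10^{-4}\eta^3$.
\end{lemma}
\begin{proof}
Suppose that $a':=|A'|\geq a:=|A|$, and put $e(y):=|(y+A')\setminus A|$. Order
$\Z^d$ lexicographically, write $A=\{y_1<\cdots<y_a\}$, and let $n_+$ and $n_-$ be
the numbers of positive and negative elements of $A'$. Then
$e(y_i)\geq n_+-(a-i)$ and $e(y_i)\geq n_--(i-1)$. Since $n_++n_-\geq a-1$, we
obtain, with $i_0:=a-n_+$,
\be\label{order}
e(y_i)\geq|i-i_0|\vee(a'-a).
\ee
As $a\geq 3$, this gives
$\sum_ie(y_i)\geq\lfloor a^2/4\rfloor\vee a(a'-a)\geq aa'/6$. Part~(a) follows by
exchangeability.

Let $\delta\leq 1/2$. By (\ref{order}), at most $4\delta a+1$ points $y\in A$
satisfy $e(y)<\delta a'$; indeed there are none if $a'\geq 2a$. Now fix $A$ and
condition $A'$ on $a'\geq a$. By Markov's inequality, for all but a fraction
$8\delta+2/a$ of the points $y\in A$, the event $e(y)\geq\delta a'$ has conditional
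probability at least $1/2$. For such points $W\geq\delta F(a)/2$, where
$F(a):=\P^*[|A'|\geq a]$. Since $\P^*[F(|A|)<\delta]\leq\delta$ and
$\E^*[1/|A|]=1/m$,
\[
\P^*[W<\delta^2/2]\leq 9\delta+2/m.
\]
For $\delta=\eta/36$ this is at most $\eta/2$, so
$\E^*[\phi(Y)W]\geq\delta^2\eta/4$.
\end{proof}

By (\ref{forward}), $\frac{\di}{\di t}m=(1-B)m^2\geq m^2/12$. On the other hand,
we can apply Lemma~\ref{L:riccati} with $t'>\tc$ and let $n\to\infty$. Together,
these give
\be\label{m}
1\leq(\tc-t)\,m(t)\leq 12,\qquad\mbox{and hence}\quad\Pi\asymp m\xi^{-d}.
\ee
We will mostly use the \emph{time}
\be
s:=\int_0^tm=\log D(t),
\ee
which runs through $[0,\infty)$ as $t$ runs through $[0,\tc)$. By (\ref{m}), its
increments are comparable to those of $-\log(\tc-t)$. A subscript $s$, $u$ or $v$
always refers to time: $t_s$ is the level at time $s$, $m_s:=m(t_s)$, $\P_s$ is the
law of the $t_s$-avalanche, and so on. We write $\Pc$ for the law of the
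$\tc$-avalanche. A dot denotes $\di/\di s$, so that
\be\label{mdot}
\dot m=(1-B)\,m.
\ee

\begin{lemma}[Large avalanches take over]\label{L:logistic}
If $\Uc$ is increasing, then $\eta_s:=\P^*_s[(A,T)\in\Uc]$ satisfies
$\dot\eta\geq\eta^2(1-\eta)/12$.
\end{lemma}
\begin{proof}
Let $m_+:=\eta m$ and $m_-:=(1-\eta)m$. By Lemma~\ref{L:riccati},
$\frac{\di}{\di t}m_-\leq m_-^2$. A graft never decreases $f=|A|1_\Uc$. If the
avalanche is not in $\Uc$ and the graft is, then $f$ increases by at least $|A'|$.
If both are in $\Uc$, we use Lemma~\ref{L:escape}(a). Thus
$\frac{\di}{\di t}m_+\geq m_-m_++m_+^2/12$, and
$\frac{\di}{\di t}\eta\geq m_-m_+^2/(12m^2)$.
\end{proof}

\subsection{Differential inequalities}\label{S:ineq}

For a symmetric summable function $f$ on $\Z^d$, write
$\hat f(k):=\sum_xf(x)\cos(k\cdot x)$, where $k\in[-\pi,\pi]^d$. Let
$\psi(k):=1-\hat p(k)\in[0,2]$. Since $A_0=\La_1$, we have
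$\xi_0^2=2d/(2d+1)$ and $\psi_0(k)\geq c|k|^2$, and $\psi_s(k)>0$ for all $s$ when
$k\neq 0$. By lattice symmetry,
\be\label{taylor}
\frac{|k|^2\xi^2}{2d}-\frac{|k|^4\,\E^*|Y|^4}{24}\leq\psi(k)\leq\frac{|k|^2\xi^2}{2}.
\ee

\begin{lemma}[Spatial spread]\label{L:spread}
Let $q\geq 4$ be even, let $Z:=(\E^*|Y|^q)^{2/q}/\xi^2$, and let $k\neq 0$. Then
\begin{gather}
B\leq\dds\log\xi^2\leq 1+B,\label{xidot}\\
\dot Z\leq(4/q-B)Z+C_q,\label{Zdot}\\
\dds\log\psi(k)=B-\psi(k)+\chi(k),\label{psidot}
\end{gather}
where $\chi(k)\geq 0$, and $\chi(k)\geq 10^{-5}\psi(k)^2$ if $\psi(k)\geq 16/m$.
In particular,
\be\label{invpsi}
\dds\,\frac{1}{\psi(k)}\leq 1-\frac{B}{\psi(k)}.
\ee
\end{lemma}
\begin{proof}
Let $\phi$ have polynomial growth. By (\ref{forward}) and (\ref{mdot}),
\[
\dds\E^*\phi(Y)=\E^*[\phi(Y+Y');\,Y+Y'\notin A]-(1-B)\,\E^*\phi(Y).
\]
Since $p$ is symmetric, the sums $\sum_{x,y\in A}p(x-y)\phi(x)$ and
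$\sum_{x,y\in A}p(x-y)\phi(y)$ are equal. In other words, $\phi(Y+Y')$ and $\phi(Y)$
have the same expectation on the event $\{Y+Y'\in A\}$. Therefore
\be\label{key}
\dds\E^*\phi(Y)=\E^*\phi(Y+Y')-(2-B)\,\E^*\phi(Y)+\E^*[\phi(Y)W].
\ee
Taking $\phi(x)=|x|^2$ gives (\ref{xidot}). For $\phi(x)=1-\cos(k\cdot x)$ we have
$\E^*\phi(Y+Y')=2\psi-\psi^2$, which gives (\ref{psidot}) with
$\chi:=\E^*[\phi(Y)W]/\psi$. The lower bound on $\chi$ is
Lemma~\ref{L:escape}(b), applied to $\phi/2$. Finally, by Taylor's formula,
$\frac12(|x+y|^q+|x-y|^q)\leq|x|^q+C_q|x|^{q-2}|y|^2$ for $|y|\leq|x|$. So for
$\phi(x)=|x|^q$, formula (\ref{key}) and Jensen's inequality yield
\[
\dds\E^*|Y|^q\leq 2\,\E^*|Y|^q+C_q\,\xi^2\big(\E^*|Y|^q\big)^{1-2/q}.
\]
Together with (\ref{xidot}), this gives (\ref{Zdot}).
\end{proof}

We need a notion of typical volume that is insensitive to the tails of $|A|$.
The function
\[
\varphi(x):=1-\frac{1-e^{-x}}{x}=\int_0^1(1-e^{-xz})\,\di z
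\]
is concave and increases from $0$ to $1$. We define $V_s$ by
$\E^*_s\varphi(|A|/V_s)=1/10$, and we call $\rho_s:=V_s/\xi_s^d$ the
\emph{density}. Since $\varphi(x)\leq x/2$ and $\varphi(1)>1/5$,
\be\label{quantile}
\P^*\big[|A|\geq V/10\big]\geq\tfrac{1}{20},\qquad\mbox{and}\qquad
\P^*\big[|A|\geq n\big]\geq\tfrac12\ \mbox{ implies }\ V\geq n.
\ee
At least half of the points of $A$ have norm at least $c|A|^{1/d}$. Hence
\be\label{volmom}
\E^*|A|^{q/d}\leq C_q\,\E^*|Y|^q\qquad(q>0).
\ee

\begin{lemma}[Small overlap increases the density]\label{L:volume}
Let $b:=1/4000$. Then
\be\label{rhodot}
\rho\leq C\qquad\mbox{and}\qquad\dds\log\rho\geq 400\,(b-B).
\ee
\end{lemma}
\begin{proof}
Since $\varphi(x)\leq x^{1/d}$, (\ref{volmom}) gives $1/10\leq C\xi V^{-1/d}$, which
is the first claim.

Put $\Phi(h):=\E^*\varphi(h|A|)$ and $\theta(h):=\E[1-e^{-h|A_t|}]$, so that
$1-\Phi=\theta/(hm)$. By (\ref{forward}),
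$\partial_s\log\theta\leq\E^*e^{-h|A|}$. Using (\ref{mdot}) and the identity
$1-e^{-x}=\varphi(x)+x\varphi'(x)$, we find that
\[
\partial_s\Phi\geq(1-\Phi)\big(\Phi+h\partial_h\Phi-B\big).
\]
At $h=1/V$ we have $\dds\log V=\partial_s\Phi/(h\partial_h\Phi)$, and by concavity
$0<h\partial_h\Phi\leq\Phi=1/10$. If $B\leq 1/100$, it follows that
$\dds\log V\geq 0.9\cdot 1.9=1.71$, while by (\ref{xidot}) and $d\leq 3$,
\[
\dds\log\xi^d\leq\tfrac32(1+B)\leq 1.515.
\]
So in this case $\dds\log\rho\geq 1/10=400b$. In general, $V$ is nondecreasing,
because by Lemma~\ref{L:logistic} the law of $|A|$ under $\P^*_s$ increases
stochastically with $s$. Hence $\dds\log\rho\geq-3$, which suffices when
$B>1/100$.
\end{proof}

\subsection{Positive density}\label{S:dense}

We call a time $s\geq 0$ \emph{good} if
\be
\int_u^sB\geq b\,(s-u)\qquad\mbox{for all }u\in[0,s].
\ee
In dynamical systems, such times are named after Pliss \cite{Pli72}. A large
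overlap does not by itself force a positive density, since the avalanche could
live on a sparse set that is nearly closed under addition. The next
proposition, which is the central step of the paper, excludes this.

\begin{proposition}[Large overlap forces a large volume]\label{P:good}
There is a constant $c_1>0$ such that
$\P^*_s\big[|A|\geq c_1\xi_s^d\big]\geq b/2$ for every good time $s$.
\end{proposition}
\begin{proof}
We will choose first a small constant $\alpha\in(0,1)$ and then a large constant
$K$. For bounded $s$ the claim is trivial, since $|A|\geq 1$. So we may assume
that $s_0:=s-K>0$ and $m_{s_0}\geq 64/b$. Since $s$ is good and $B$ is continuous,
$B_s\geq b$. Since $0\leq B\leq 1$, we also have, for each $a\in(0,1)$,
\be\label{pliss}
\int_v^uB\geq a\int_v^uB\geq ab\,(s-v)-a\,(s-u)\qquad(0\leq v\leq u\leq s).
\ee
We call $k\in[-\pi,\pi]^d$ \emph{high} if $|k|\geq 1/\xi_{s_0}$.

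\emph{Step 1: $\psi_{s_0}(k)\geq c_\alpha e^{-\alpha K}$ for all high $k$.}
Let $a:=\alpha b/2$ and choose an even $q\geq 8/(ab)$. By (\ref{pliss}),
$\int_v^u(4/q-B)\leq a(s-u)-ab(u-v)/2$. Solving (\ref{Zdot}) from time $0$, we get
$Z_u\leq C_\alpha e^{a(s-u)}$, and hence
\[
\E^*_u|Y|^4\leq C_\alpha e^{\alpha b(s-u)}\xi_u^4\qquad(u\leq s).
\]
By (\ref{taylor}), there is a $c'_\alpha\in(0,1)$ such that
$\psi_u(k)\geq|k|^2\xi_u^2/(4d)$ whenever
\be\label{lowfreq}
|k|^2\xi_u^2\leq c'_\alpha e^{-\alpha b(s-u)}.
\ee
Let $k$ be high, so that (\ref{lowfreq}) fails at $u=s_0$. If it holds at $u=0$,
choose $u\in[0,s_0]$ for which it is an equality. Otherwise take $u:=0$ and use
$\psi_0(k)\geq c|k|^2$. In both cases
$1/\psi_u(k)\leq C_\alpha e^{\alpha b(s-u)}$. Now (\ref{invpsi}), and (\ref{pliss})
with $a=\alpha$, give
\[
\frac{1}{\psi_{s_0}(k)}\leq\frac{e^{-\int_u^{s_0}B}}{\psi_u(k)}
+\int_u^{s_0}e^{-\int_v^{s_0}B}\,\di v\leq C_\alpha e^{\alpha K}.
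\]

\emph{Step 2: $J(k):=\int_{s_0}^s(\psi_u(k)-B_u)\,\di u\geq\alpha K$ for all high $k$.}
Integrating (\ref{psidot}) and using Step~1, we see that for $K$ large, depending
on $\alpha$,
\be\label{J}
J(k)=\int_{s_0}^s\chi_u(k)\,\di u-\log\frac{\psi_s(k)}{\psi_{s_0}(k)}
\geq\int_{s_0}^s\chi_u(k)\,\di u-2\alpha K.
\ee
Assume that $\alpha\leq b/4$. As $s$ is good and $\chi\geq 0$, (\ref{J}) implies
$\int_{s_0}^s\psi_u(k)\,\di u\geq bK/2$. Since $\psi\leq 2$, the set of $u\in[s_0,s]$
with $\psi_u(k)\geq b/4$ has measure at least $bK/8$. On this set
$\psi_u(k)\geq 16/m_u$, so Lemma~\ref{L:spread} gives
$\int_{s_0}^s\chi_u(k)\,\di u\geq 10^{-5}b^3K/128$. With $\alpha:=10^{-8}b^3$ this is
at least $3\alpha K$, and the claim follows from (\ref{J}).

\emph{Step 3: sparse sets have a small overlap.}
By (\ref{forward}), $\dot g\leq g*p$ pointwise. Iterating the integrated form of
this inequality, we obtain
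\[
p_s\leq f:=\frac{1}{m_s}\,g_{s_0}*\sum_{j\geq 0}\frac{1}{j!}
\Big(\int_{s_0}^sp_u\,\di u\Big)^{*j}.
\]
By (\ref{mdot}), $\hat f=\hat p_{s_0}e^{-J}$. Thus $|\hat f(k)|\leq e^{-\alpha K}$ for
high $k$, and $|\hat f(k)|\leq e^K$ for all $k$. For any finite nonempty set $A$,
Parseval's identity gives
\[
\frac{1}{|A|}\sum_{x,y\in A}p_s(x-y)
\leq\frac{1}{|A|}\int_{[-\pi,\pi]^d}\Big|\sum_{x\in A}e^{ik\cdot x}\Big|^2\hat f(k)\,
\frac{\di k}{(2\pi)^d}
\leq e^{-\alpha K}+e^K|A|\,\xi_{s_0}^{-d}.
\]
Take $K$ so large that also $e^{-\alpha K}\leq b/4$, and let $c_1:=be^{-4K}/4$.
By (\ref{xidot}), $\xi_s\leq e^K\xi_{s_0}$, so the right-hand side is at most $b/2$
if $|A|<c_1\xi_s^d$. The left-hand side is always at most one. By (\ref{B}), we
conclude that $b\leq B_s\leq b/2+\P^*_s[|A|\geq c_1\xi_s^d]$.
\end{proof}

\begin{proposition}[A single length scale]\label{P:scale}
One has $\rho\asymp 1$. Moreover, for all $0\leq u\leq s$, $q>0$ and
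$k\in[-\pi,\pi]^d$,
\begin{gather}
\int_u^sB\geq b\,(s-u)-C,\label{Bint}\\
c\,e^{b(s-u)/2}\leq\xi_s/\xi_u\leq e^{s-u},\qquad
e^{(s-u)/12}\leq m_s/m_u\leq C e^{(1-b)(s-u)},\label{growth}\\
\E^*|Y|^q\leq C_q\xi^q,\qquad\E^*|A|^q\leq C_q\xi^{dq},\qquad
\P^*\big[|A|\geq c\,\xi^d\big]\geq\tfrac{1}{20},\label{moments}\\
\psi(k)\geq c\,\big(1\wedge|k|^2\xi^2\big).\label{infrared}
\end{gather}
\end{proposition}
\begin{proof}
By Lemma~\ref{L:logistic}, there is a constant $K$ such that an increasing class
with $\P^*$-probability at least $b/2$ has probability at least $1/2$ a time $K$
later. By Proposition~\ref{P:good}, (\ref{quantile}) and (\ref{xidot}), it follows
that $\rho_{v+K}\geq c_1e^{-3K}$ for every good $v$.

Given $s\geq K$, let $v$ be a point where $u\mapsto\int_0^u(B-b)$ attains its
maximum over $[0,s-K]$. Then $v$ is good and $\int_v^{s-K}(B-b)\leq 0$. Since
$0\leq B\leq 1$, the latter implies $\int_{v+K}^s(B-b)\leq K$. By (\ref{rhodot}),
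$\rho_s\geq e^{-400K}\rho_{v+K}\geq c$. On $[0,K]$, $\rho$ is continuous and
positive. So $\rho\asymp 1$.

Integrating (\ref{rhodot}) now gives (\ref{Bint}), and (\ref{growth}) follows from
(\ref{xidot}), (\ref{mdot}) and $B\leq 11/12$. For even $q>4/b$, (\ref{Zdot}) and
(\ref{Bint}) show that $Z$ is bounded. This gives the first bound in
(\ref{moments}), and the other two follow from (\ref{volmom}) and
(\ref{quantile}). By (\ref{taylor}), there is a $c_2$ such that (\ref{infrared})
holds when $|k|\xi\leq c_2$. If $|k|\xi_s>c_2$, then $\psi_u(k)\geq c$ for some
$u\leq s$: either there is a $u$ with $|k|\xi_u=c_2$, or we can take $u=0$. Then
(\ref{invpsi}) and (\ref{Bint}) give $1/\psi_s(k)\leq C$.
\end{proof}

We call a function $X\geq 1$ of $(A,T)$ a \emph{size} if all classes $\{X\geq x\}$
are increasing. The volume, the inradius and the duration are sizes. We call
positive numbers $(x_s)_{s\geq 0}$ a \emph{scale} for $X$ if
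\be\label{scale}
\P^*_s[X\geq c\,x_s]\geq c\qquad\mbox{and}\qquad x_s\leq Ce^{C(s-u)}x_u
\qquad(0\leq u\leq s).
\ee
We have just proved that $\xi^d$ is a scale for $|A|$.

\begin{lemma}[Lower tails]\label{L:tail}
Let $(x_s)$ be a scale for a size $X$. Then for all $s\geq 0$ and $0<\delta\leq c$,
\be\label{tail}
\P^*_s[X<\delta x_s]\leq C\delta^c,\qquad
\Ec\big[|A|;\,|A|<\infty,\,X<\delta x_s\big]\leq C\delta^cm_s.
\ee
\end{lemma}
\begin{proof}
For small $\delta$ we can choose $K\geq c\log(1/\delta)$ such that
$\delta x_s\leq 1$ for $s<K$, while $\P^*_{s-K}[X\geq\delta x_s]\geq c$ for $s\geq K$.
In the first case the event $\{X<\delta x_s\}$ is empty. In the second,
Lemma~\ref{L:logistic} shows that its $\P^*_s$-probability is at most $e^{-cK}$.
This proves the first bound. By (\ref{m}), for small $\delta$ it implies that
$m_-(t_s):=\E_s[|A|;X<\delta x_s]\leq\frac12(\tc-t_s)^{-1}$.
Lemma~\ref{L:riccati} then gives $m_-(\tc)\leq 2m_-(t_s)$.
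\end{proof}

\subsection{Balls inside the avalanche}\label{S:balls}

We will show that many sites of an avalanche are covered by exponentially many
pieces that are a time $K$ younger. The probability of a hole near such a site
is doubly exponentially small in $K$, which is enough for an induction on scales.

\begin{lemma}[Multiple covering]\label{L:cover}
There is a constant $\eta>0$ with the following property. Let $u\leq s$ and let
$\Gamma\subset\Z^d$ satisfy $p_u(\Gamma)\geq 1/2$. In the $t_s$-avalanche, let $L(x)$
be the number of $t_u$-pieces whose range contains $x$ and whose origin lies in
$x-\Gamma$. Then
\be\label{cover}
\sum_x\P_s\Big[L(x)\geq\tfrac14\exp\int_u^sB\Big]\geq 2\eta\,m_s.
\ee
\end{lemma}
\begin{proof}
Fix $u$ and let $s$ vary. A graft at $y$ adds to $L$ an independent copy of $L$,
translated by $y$. Put $\ell(x):=\E L(x)$, $\mu:=\sum_x\ell(x)$ and
$S:=\E\sum_xL(x)^2$. Note that $\mu\leq(2d+1)D<\infty$ and
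$\mu_u=S_u=p_u(\Gamma)m_u$. As in (\ref{forward}), $\dot\mu=\mu$ and
\[
\dot S\leq S+\frac{2}{m}\,\E\sum_xL(x)\,(1_A*\ell)(x)\leq S+2\mu\sqrt{S/m},
\]
by the inequalities of Cauchy-Schwarz and Young. To be precise, we first replace
$L$ by $L\wedge N$ in $S$ and in this display, and let $N\to\infty$ at the end.
By (\ref{mdot}), $z:=\sqrt{Sm}/\mu$ satisfies
\[
\dot z\leq 1-Bz/2,\qquad z_u\leq\sqrt2.
\]
So $z\leq C$ by (\ref{Bint}). Since $L$ vanishes outside $A$, the sites with
$L(x)<\mu/(2m)$ contribute at most $\mu/2$ to $\mu$. By Cauchy-Schwarz, the
expected number of other sites is at least $\mu^2/(4S)\geq cm$. Finally,
$\mu_s/m_s=p_u(\Gamma)\exp\int_u^sB$.
\end{proof}

Let $g^r_s(x):=\P_s[x+\La_r\subset A]$ and $m^r_s:=\sum_xg^r_s(x)$.

\begin{lemma}[Pointwise lower bound]\label{L:point}
For each $M\geq 1$ there is a $c_M>0$ such that for all $r,s\geq 0$, the bound
$m^r_s\geq\eta m_s$ implies
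\be
g^r_{s+1}(x)\geq c_M\,m_{s+1}\,\xi_{s+1}^{-d}\qquad(|x|\leq M\xi_{s+1}).
\ee
\end{lemma}
\begin{proof}
By (\ref{forward}),
\[
\frac{\di}{\di t}g^r(x)\geq\sum_y\P[y\in A_t,\ x+\La_r\not\subset A_t]\,g^r(x-y)
\geq(g*g^r)(x)-m\,g^r(x).
\]
That is, $\dot g^r\geq p*g^r-g^r$. Since $p_u\geq e^{-1}p_s$ for $u\in[s,s+1]$,
\[
g^r_{s+1}\geq\sum_{j\geq 0}\frac{e^{-j-1}}{j!}\,p_s^{*j}*g^r_s.
\]
As $g^r_s\leq g_s$, Chebyshev's inequality shows that $g^r_s$ has mass at least
$\eta m_s/2$ within distance $\sqrt{2/\eta}\,\xi_s$ of the origin. It therefore
suffices to find, for each $M\geq 1$, constants $j_M$ and $c_M$ such that at all
times
\be\label{lclt}
\sum_{j\leq j_M}p^{*j}(x)\geq c_M\,\xi^{-d}\qquad(|x|\leq M\xi).
\ee
Let $h(x):=\P^*[Y=x,\ |A|\geq c\xi^d]$, with $c$ as in (\ref{moments}). This
function is symmetric and satisfies $h\leq p$, $h\leq C\xi^{-d}$ and
$\hat h\geq\hat h(0)-\psi\geq\frac{1}{20}-\psi$. For $N\geq M^2\vee 20$, consider
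\[
F(x):=\sum_{j\geq 0}e^{-N}\frac{N^j}{j!}\,(h*h*p^{*j})(x)
=\int_{[-\pi,\pi]^d}\hat h(k)^2e^{-N\psi(k)}\cos(k\cdot x)\,\frac{\di k}{(2\pi)^d}.
\]
Let $|x|\leq M\xi$. The integrand is nonnegative for $|k|\leq 1/(M\xi)$, and by
(\ref{taylor}) it is at least $c$ for $|k|\leq 1/(\sqrt N\xi)$. For $|k|>1/(M\xi)$
we use (\ref{infrared}) and Parseval's identity. This gives
\[
F(x)\geq\big(cN^{-d/2}-Ce^{-cN/M^2}\big)\,\xi^{-d}.
\]
Fix $N$ such that the bracket is positive. Since $h*h*p^{*j}\leq C\xi^{-d}$, we
lose at most half of this bound if we cut off the sum defining $F$ at a large
enough constant. As $h\leq p$, this proves (\ref{lclt}).
\end{proof}

\begin{proposition}[Inradius and duration]\label{P:balls}
The function $\xi$ is a scale for the inradius, and $D/\Pi$ is a scale for the
duration.
\end{proposition}
\begin{proof}
The growth condition in (\ref{scale}) follows from (\ref{growth}), since
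$D/\Pi\asymp e^s\xi^d/m$.

For the duration, apply Lemma~\ref{L:cover} with $u=0$ and $\Gamma=\Z^d$. The
pieces are then single steps, so $\sum_xL(x)=(2d+1)T$, while
$\exp\int_0^sB=(2d+1)D/m$. If $G\leq|A|$ is the number of sites for which the
event in (\ref{cover}) occurs, then $T\geq GD/(4m)$ and $\E^*[G/|A|]\geq 2\eta$.
Hence $\P^*[G\geq\eta|A|]\geq\eta$. By Lemma~\ref{L:tail} for the volume, it
follows that $\P^*[T\geq c\,\xi^dD/m]\geq\eta/2$.

We turn to the inradius. Let
\[
\Gamma_u:=\big\{x:|x|\leq M\xi_u,\ p_u(x)\leq M\xi_u^{-d}\big\}.
\]
At most $\xi_u^d/M$ sites violate the second condition, so
\[
1-p_u(\Gamma_u)\leq M^{-2}+\E^*_u\Big[1\wedge\frac{\xi_u^d}{M|A|}\Big].
\]
By Lemma~\ref{L:tail}, we can fix $M$ such that $p_u(\Gamma_u)\geq 1/2$ for all $u$.
Let $K\geq 1$ be a large constant and $r_s:=e^{-K}\xi_s$. We claim that
\be\label{induct}
m^{r_s}_s\geq\eta\,m_s\qquad(s\geq 0).
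\ee
This implies $\P^*_s[I\geq r_s/2]\geq\eta$, which is what we need. For $s\leq K$
we have $r_s<1$, so $\La_{r_s}=\{0\}$ and (\ref{induct}) is trivial. Let $s>K$ and
assume that (\ref{induct}) holds at time $s-K$. Put $u:=s-K+1$ and $r:=r_{s-K}$.
By Lemma~\ref{L:point}, applied with $M+1$, there is a $c_3>0$, not depending on
$K$, such that
\be\label{compare}
g^r_u(z-y)\geq c_3\,g_u(x-y)\qquad\mbox{whenever }x-y\in\Gamma_u
\mbox{ and }|z-x|\leq\xi_u.
\ee

Fix $x,z$ with $|z-x|\leq\xi_u$, define $L$ with $\Gamma=\Gamma_u$, and reveal the
$t_u$-pieces of the $t_s$-avalanche one by one. Call a piece a \emph{success} if
its range contains $z+\La_r$. Call it a \emph{failure} if it is counted by $L(x)$
and is not a success. By (\ref{compare}), given the past and the origin of the
next piece, a success is at least $c_3$ times as likely as a failure. Hence,
from any stopping time on, the conditional probability that there is a further
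failure, with no success before it, is at most $(1+c_3)^{-1}$. The probability
that there is any failure at all is at most $g_s(x)$. So, for each integer
$n\geq 1$,
\[
\P_s\big[L(x)\geq n,\ z+\La_r\not\subset A\big]\leq(1+c_3)^{1-n}g_s(x).
\]
We take $n:=\lceil\frac14\exp\int_u^sB\rceil$, which is at least $ce^{bK}$ by
(\ref{Bint}). Since $r_s\leq\xi_u\leq e^{K+1}r$, the ball $x+\La_{r_s}$ is covered
by at most $Ce^{dK}$ balls $z+\La_r$ with $|z-x|\leq\xi_u$. Summing over these $z$
and over $x$, and using Lemma~\ref{L:cover}, we get
\[
m^{r_s}_s\geq\Big(2\eta-Ce^{dK}(1+c_3)^{1-ce^{bK}}\Big)m_s.
\]
The constants here do not depend on $K$. For large $K$, this proves
(\ref{induct}) at time $s$.
\end{proof}

\subsection{The radius}\label{S:radius}

Avalanches that travel far while covering few sites are hardly seen by the law
$\P^*$, so they need a separate argument.

\begin{proposition}[Thin avalanches are short]\label{P:radius}
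There are constants $q\geq 2d$ and $c_4\in(0,1)$ such that
\be\label{thin}
\Ec\big[R^q;\,|A|\leq c_4\xi_s^d\big]\leq C\,m_s\,\xi_s^{q-d}\qquad(s\geq 0).
\ee
\end{proposition}
\begin{proof}
Fix $q\geq 2d$ with $e^{(q-d)b/4}\geq 8$, and let $H(t):=\E[R_t^q]$. Let $t<\tc$ and
$t\leq t'\leq\tc$. Below, $g,m,\xi$ and $Y$ refer to the level $t$.

We arrange the $t$-pieces of the $t'$-avalanche in a tree. The root is the first
piece, and the parent of any other piece is the last earlier piece whose range
contains its origin. Label a piece of generation $j$ by the word
$(z_1,\ldots,z_j)$ of displacements between the successive origins along its
ancestral line. No word occurs twice, and the label of the next piece is
determined by the past. We may therefore construct the avalanche by attaching in
advance to each word an independent $t$-avalanche, together with the fitnesses
that it leaves behind. The word $(z_1,\ldots,z_j)$ can occur only if, for each
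$l<j$, the avalanche attached to $(z_1,\ldots,z_l)$ has $z_{l+1}$ in its range and
leaves a fitness of at most $t'$ there. By fact~(i), this event has probability
at most $\prod_{l=1}^j(t'-t)g(z_l)$. It is independent of the avalanche attached
to the word itself.

Let $\Gc_j$ be generation $j$, let $y^i$ be the origin of piece $i$, and let $R^i$ be
its radius, measured from $y^i$. We have shown that for $f\geq 0$,
\be\label{many}
\E\sum_{i\in\Gc_j}f(y^i,R^i)\leq\lambda^j\,\E f(Y_1+\cdots+Y_j,R_t),
\qquad\lambda:=(t'-t)\,m,
\ee
where the $Y_l$ have law $p$ and are independent of each other and of $R_t$. If
$f$ depends only on $R^i$, and we sum only over pieces whose ancestors all have
volume at most $n$, then the same argument applies with $\lambda$ replaced by
$\lambda_n:=\lambda\,\P^*[|A|\leq n]$.

\emph{Small volume.} Let $n:=c_4\xi^d$. Since $\lambda\leq 12$, Lemma~\ref{L:tail}
allows us to choose $c_4$ so small that $(\sum_{j\geq 0}\lambda_n^{j/q})^q\leq 2$.
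We have $R_{t'}\leq\sum_j\max_{i\in\Gc_j}R^i$, and if $|A_{t'}|\leq n$ then all pieces
have volume at most $n$. By Minkowski's inequality,
\be\label{small}
\E\big[R_{t'}^q;\,|A_{t'}|\leq n\big]\leq 2H(t).
\ee
Taking $t'=\tc$, we see that it remains to prove $H\leq Cm\xi^{q-d}$.

\emph{Large volume.} Now let $t':=t+1/(2m)$, so that $\lambda=1/2$. By (\ref{m})
and Lemma~\ref{L:riccati}, $t'<\tc$ and $m(t')\leq 2m$. So the time between the
levels $t$ and $t'$ lies in $[\frac12,1]$, and the event $F:=\{|A_{t'}|>n\}$
satisfies $\P[F]\leq Cm\xi^{-d}$. Call a piece $i\in\Gc_j$ \emph{long} if
$R^i\geq\xi/(j+1)^2$. Let $U$ be the maximum of $|y^i|$ over all long pieces (zero
if there are none) and let $\bar R:=\max_iR^i$. Following the ancestral line of any
piece back to the last long piece on it, we see that
\[
R_{t'}\leq\bar R+U+2\xi.
\]
By (\ref{many}), (\ref{moments}) and Markov's inequality, $\E[\bar R^q]\leq 2H(t)$ and
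\[
\E[U^{2q}]\leq\sum_{j\geq 1}2^{-j}j^{2q}\,\E^*|Y|^{2q}\,(j+1)^{2q}\xi^{-q}H(t)
\leq C\xi^qH(t).
\]
Using $R_{t'}^q\leq 2\bar R^q+C(U^q+\xi^q)$ and Cauchy-Schwarz, we get
\[
\E[R_{t'}^q;F]\leq 4H(t)+C\sqrt{H(t)\,\xi^q\,\P[F]}+C\xi^q\,\P[F]
\leq 5H(t)+Cm\xi^{q-d}.
\]
Together with (\ref{small}), this gives
\be\label{recursion}
H(t')\leq 7H(t)+C\,m(t)\,\xi(t)^{q-d}.
\ee
Iterate the map $t\mapsto t'$, starting from $t=0$, where $H(0)=1$. By
(\ref{growth}) and the choice of $q$, any $j$ consecutive steps multiply
$m\xi^{q-d}$ by at least $c\,8^j$. So (\ref{recursion}) implies
$H\leq Cm\xi^{q-d}$ along this sequence of levels. By monotonicity of $H$ and
(\ref{growth}), the same holds at all levels below $\tc$.
\end{proof}

\subsection{Proof of the theorems}

Throughout, $t=t_s$ and $\eps=\tc-t$, and we write $Q(n):=\Pc[|A|\geq n]$. By
(\ref{growth}), each of the scales $\xi$, $\xi^d$ and $D/\Pi$ satisfies
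\be\label{regular}
ce^{c(s-u)}\leq x_s/x_u\leq Ce^{C(s-u)}\qquad(u\leq s),
\ee
while $\Pi$ changes by a bounded factor in bounded time. So if we prove an upper
or lower bound of order $\Pi_s$ on $\Pc[X\geq ax_s]$, for one constant $a$ and all
$s$, then by shifting $s$ we get it for every constant $a$. (For bounded $s$, upper
bounds are trivial.) We use this without further mention.

\begin{proof}[Proof of Theorem~\ref{T:hyper}, except for (\ref{duration})]
Since $\E|A_t|^j=m\,\E^*|A|^{j-1}$, the statement about moments follows from
(\ref{moments}) and (\ref{m}).

\emph{Lower bounds at $\tc$.} Let $X$ be the volume, the inradius or the duration,
with its scale $x_s$. By monotonicity in the level and Cauchy-Schwarz,
\[
\Pc[X\geq cx_s]\geq\P_s[X\geq cx_s]
\geq\frac{\big(m\,\P^*_s[X\geq cx_s]\big)^2}{\E|A_t|^2}\geq c\,\Pi.
\]
Since $R\geq I$, this also covers the radius.

\emph{Upper bounds.} By Lemma~\ref{L:tail} and (\ref{m}), if $n_0:=c\,\xi^d$ with
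$c$ small enough, then $\E[|A_t|\wedge n_0]=m\,\E^*[1\wedge(n_0/|A|)]\leq 1/(6\eps)$.
Lemma~\ref{L:riccati} gives
\be\label{window}
\E\big[|A_{t'}|\wedge n_0\big]\leq\frac{1}{4\eps}\qquad(t'\leq\tc+\eps).
\ee
Hence $\P[|A_{\tc+\eps}|\geq n_0]\leq C\Pi$. This proves the upper bounds for the
volume and for the probability of an infinite avalanche. By (\ref{thin}),
\[
\Pc[R\geq\xi]\leq Q(c_4\xi^d)+Cm\xi^{-d}\leq C\Pi.
\]
For the duration, take $f=(T\wedge N)1_{\{|A|\leq n_0\}}$ in (\ref{forward}). The sum
there is at most $(|A|\wedge n_0)f(A',T')$. By (\ref{window}) and Gronwall's
inequality on $[t,\tc]$, letting $N\to\infty$, we get
$\Ec[T;|A|\leq n_0]\leq e^{1/4}D$. So
$\Pc[T\geq D/\Pi]\leq Q(n_0)+e^{1/4}\Pi\leq C\Pi$.

\emph{Lower bound above $\tc$.} We now know that $nQ(2n)\asymp m_u$ when
$n=\xi_u^d$. By (\ref{growth}), $m_u/m_s\geq(\xi_u/\xi_s)^{1/12}$ for $u\geq s$. Thus
\[
nQ(2n)\geq c\,2^{j/36}/\eps\qquad\mbox{for }n=2^j\xi^d,\ j\geq 0.
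\]
At levels above $\tc$, a finite avalanche with volume at least $n$ receives
grafts with volume at least $2n$ at rate at least $nQ(2n)$. Therefore, given
$|A_{\tc}|\geq 2^{j_0}\xi^d$, the expected further increase of the level before the
range is infinite is at most $C\eps\sum_{j\geq j_0}2^{-j/36}$. For a large constant
$j_0$ this is less than $\eps/2$, and Markov's inequality gives
$\P[T_{\tc+\eps}=\infty]\geq\frac12Q(2^{j_0}\xi^d)\geq c\,\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:power}]
Recall that $D_s=e^s$ and that the increments of $s$ and $-\log(\tc-t)$ are
comparable. So (\ref{growth}) gives all bounds on $f(t')/f(t)$, except for the
lower bound when $f=1/\Pi$. For this, we need to show that
\be\label{decay}
\Pi_s\leq Ce^{-c(s-u)}\,\Pi_u\qquad(u\leq s).
\ee
By (\ref{moments}), we can choose $n_1=c\,\xi^d$ and $n_2=C\xi^d$ such that
$\P^*[n_1\leq|A|\leq n_2]\geq 1/40$. Then the event $\{n_1\leq|A_t|\leq n_2\}$ has
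probability at least $c\,\Pi$. Condition on it and raise the level to $\tc$. As
long as the volume is at most $2n_2$, grafts arrive at rate at most $2n_2$, and
their volumes are stochastically smaller than $|A_{\tc}|$. So the conditional
probability that $|A_{\tc}|\leq 2n_2$ is at least $\P[\Sigma\leq n_2]$, where $\Sigma$
is the sum of a Poisson number, with mean $2n_2\eps$, of independent copies of
$|A_{\tc}|$.

By (\ref{window}), the number of summands larger than $n_0$ is Poisson with mean
at most $n_2/(2n_0)\leq C$. The sum of the other summands is independent of this
number and has mean at most $n_2/2$. Hence $\P[\Sigma\leq n_2]\geq c$, and
\[
Q(n_1)-Q(3n_2)\geq c\,\Pi\geq c\,Q(n_1).
\]
As $s$ varies, $n_1$ takes all large values, and $n_2/n_1$ is constant. By
iteration, $Q(n')\leq C(n/n')^cQ(n)$ for $\xi_0^d\leq n\leq n'$. Since
$Q(\xi^d)\asymp\Pi$, (\ref{growth}) now gives (\ref{decay}). The last sentence of
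the theorem follows from (\ref{hyper}), (\ref{regular}) and the bounds on $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:compact} and of (\ref{duration})]
The function $\xi$ is continuous and unbounded with $\xi_0<1$, so each $r\geq 1$ is
of the form $\xi_s$. Since $\Pc[R\geq\xi_s]\asymp\Pi_s$, it suffices to show that
each of the unwanted events, intersected with $\{R\geq\xi_s\}$, has probability at
most $C\delta^c\Pi_s$. We may assume that $\delta$ is small.

For the events $\{R>\xi_s/\delta\}$ and $\{T>\delta^{-1}D_s/\Pi_s\}$, apply
(\ref{hyper}) at time $s+c\log(1/\delta)$, and use (\ref{regular}) and
(\ref{decay}).

Next, we claim that for $0<a\leq c_4$,
\be\label{nothin}
\Pc\big[R\geq\xi_s,\ |A|\leq a\xi_s^d\big]\leq Ca\,\Pi_s.
\ee
The event is empty unless there is a $u\leq s$ with $c_4\xi_u^d=a\xi_s^d$. In that
case, (\ref{thin}) at time $u$ bounds its probability by
$Cm_u\xi_u^{q-d}\xi_s^{-q}\leq C(\xi_u/\xi_s)^{q-d}\,\Pi_s$. Since $q\geq 2d$, this
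proves (\ref{nothin}).

Finally, let $X$ be the inradius or the duration, with the scale $x_s$ from
Proposition~\ref{P:balls}. The critical avalanche is finite by
Theorem~\ref{T:power}, so (\ref{nothin}), the second bound in (\ref{tail}) and
Markov's inequality give
\[
\Pc[R\geq\xi_s,\ X<\delta x_s]\leq Ca\,\Pi_s+\frac{C\delta^cm_s}{a\,\xi_s^d}
\leq C\big(a+\delta^c/a\big)\Pi_s.
\]
Choosing $a=\delta^{c/2}$ completes the proof.
\end{proof}

\subsection{Some concluding remarks}

We have not shown that the exponents $\nu$ and $\gamma$ exist, not even for $d=1$.
By (\ref{mdot}), (\ref{m}) and (\ref{key}), their existence amounts to the
convergence of the time averages of $B$ and of $\E^*[|Y|^2W]/\xi^2$. In
particular, if the average of $B$ tends to $\bar B$, then $\gamma=1/(1-\bar B)$.
Our estimates show that the rescaled avalanches do not degenerate as
$s\to\infty$, but they do not exclude that their law keeps oscillating.

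The assumption $d\leq 3$ was essential only in Lemma~\ref{L:volume}. When the
overlap is small, $\log V$ grows at a rate close to $2$ or more, and $\log\xi$ at a
rate close to $1/2$ or less. The ratio of these two rates is the dimension $4$
found in \cite{BP00}. For $d=4$, the simulations in that paper suggest that the
density $\rho$ tends to zero logarithmically, and for $d>4$ that it does so
polynomially. Our arguments do not give such upper bounds.

\begin{thebibliography}{PMB96}

\bibitem[AB87]{AB87}
M.~Aizenman and D.J.~Barsky.
Sharpness of the phase transition in percolation models.
\emph{Commun.\ Math.\ Phys.}~108 (1987), 489--526.

\bibitem[BP00]{BP00}
S.~Boettcher and M.~Paczuski.
$d_c=4$ is the upper critical dimension for the Bak-Sneppen model.
\emph{Phys.\ Rev.\ Lett.}~84 (2000), 2267--2270.

\bibitem[BS93]{BS93}
P.~Bak and K.~Sneppen.
Punctuated equilibrium and criticality in a simple model of evolution.
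\emph{Phys.\ Rev.\ Lett.}~71 (1993), 4083--4086.

\bibitem[DMV98]{DMV98}
P.~De Los Rios, M.~Marsili, and M.~Vendruscolo.
High-dimensional Bak-Sneppen model.
\emph{Phys.\ Rev.\ Lett.}~80 (1998), 5746--5749.

\bibitem[FS16]{FS16}
M.~Formentin and J.M.~Swart.
The limiting shape of a full mailbox.
\emph{ALEA}~13(2) (2016), 1151--1164.

\bibitem[H\'en26a]{Hen26a}
O.~H\'enard.
Critical avalanche tails in the one-dimensional anisotropic Bak-Sneppen model.
Preprint (2026), arXiv:2608.10992.

\bibitem[H\'en26b]{Hen26b}
O.~H\'enard.
Avalanche sharpness and the stationary state of the Bak-Sneppen model on $\Z^d$.
Preprint (2026), arXiv:2611.21862.

\bibitem[Hut22]{Hut22}
T.~Hutchcroft.
Critical cluster volumes in hierarchical percolation.
ArXiv:2211.05686 (2022).

\bibitem[Kes87]{Kes87}
H.~Kesten.
Scaling relations for 2D-percolation.
\emph{Commun.\ Math.\ Phys.}~109 (1987), 109--156.

\bibitem[KN11]{KN11}
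G.~Kozma and A.~Nachmias.
Arm exponents in high dimensional percolation.
\emph{J.\ Amer.\ Math.\ Soc.}~24 (2011), 375--409.

\bibitem[Mas96]{Mas96}
S.~Maslov.
Infinite hierarchy of exact equations in the Bak-Sneppen model.
ArXiv:adap-org/9601003 (1996).

\bibitem[MS12]{MS12}
R.~Meester and A.~Sarkar.
Rigorous self-organised criticality in the modified Bak-Sneppen model.
\emph{J.\ Stat.\ Phys.}~149 (2012), 964--968.

\bibitem[MZ03]{MZ03}
R.~Meester and D.~Znamenski.
Limit behavior of the Bak-Sneppen evolution model.
\emph{Ann.\ Probab.}~31(4) (2003), 1986--2002.

\bibitem[MZ04]{MZ04}
R.~Meester and D.~Znamenski.
Critical thresholds and the limit distribution in the Bak-Sneppen model.
\emph{Commun.\ Math.\ Phys.}~246(1) (2004), 63--86.

\bibitem[Pli72]{Pli72}
V.A.~Pliss.
On a conjecture of Smale.
\emph{Differ.\ Uravn.}~8 (1972), 268--282.

\bibitem[PMB96]{PMB96}
M.~Paczuski, S.~Maslov, and P.~Bak.
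Avalanche dynamics in evolution, growth, and depinning models.
\emph{Phys.\ Rev.\ E}~53 (1996), 414--443.

\bibitem[Swa17]{Swa17}
J.M.~Swart.
A simple rank-based Markov chain with self-organized criticality.
\emph{Markov Process.\ Relat.\ Fields}~23 (2017), 87--102. ArXiv:1405.3609.

\end{thebibliography}
\end{document}
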